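\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[unicode]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rk}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Fb}{\bar{\mathbf{F}}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
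\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{subsection}

\begin{document}

\title{Reed-Solomon codes on quotients of Bruhat-Tits buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct codes of constant rate on finite quotients of the Bruhat-Tits building of $\PGL_n$, for every $n\geq 3$, whose local views lie in Reed-Solomon codes of arbitrarily small rate. The codes are locally testable and multiplicative, and the rate is obtained from mod $p$ automorphic forms on unitary Shimura varieties.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A Tanner code \cite{Ta} is a long code defined by requiring many small sets of coordinates to lie in short \emph{local codes}. On an expander graph this gives the expander codes of Sipser-Spielman \cite{SS}. On a square complex it gives the locally testable codes of constant rate and distance of Dinur-Evra-Livne-Lubotzky-Mozes \cite{DELLM} and Panteleev-Kalachev \cite{PK}.

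The introduction of \cite{DELLM} records an earlier plan, which was left open there (see also \cite{DELLM2}). One takes a finite quotient of the Bruhat-Tits building of $\PGL_n$, such as a Ramanujan complex \cite{LSV}, and places a symbol on each chamber. The chambers around a face of codimension one form a projective line, on which one imposes a Reed-Solomon code. The problem is to obtain rate, distance and local testability for the resulting code. The known testing arguments for Reed-Solomon codes need small local rate, and so does multiplication of codewords. Counting constraints, however, gives a positive global rate only when the local rate exceeds $1-1/n$.

The work closest to this problem is that of Dinur-Liu-Zhang \cite{DLZ}, who study Reed-Solomon local codes on coset complexes. In dimension two they prove local testability for local rate below $1/4$ and constant rate for local rate above $2/3$, and they ask whether both can hold at once. On graphs, Kopparty-Tamo \cite{KT} obtain constant rate for every local rate, with a degree that grows with the length.

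We obtain the rate from geometry. The chambers are realized as the smallest stratum in the flag space of a compact unitary Shimura variety in characteristic $p$. Automorphic forms are plentiful there because they can be reduced from characteristic zero. Hasse invariants show that a form whose weight is a small multiple of $p$ is determined by its values on the smallest stratum.

Two earlier works are close to this part of the argument. Maeda \cite{Ma} obtains asymptotically good codes by evaluating Siegel modular forms at superspecial points, and bounds their distance by an intersection argument along the flag strata of \cite{EvdG}. Our Proposition \ref{restrict} is an argument of the same type. Helm-Tian-Xiao \cite{HTX} relate the supersingular loci of certain unitary Shimura varieties to Hecke correspondences for $\GL_n$. We use their moduli problem, over a totally real field of degree exactly $n$ and with signature $(1,n-1)$ at every real place. For this choice each vertex of a face of codimension one provides a rational curve of small degree through the chambers around that face. We define the codes by imposing all $n-1$ resulting Reed-Solomon conditions, and this is what allows us to test them.

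\begin{theo}[Theorem \ref{main}]\label{1}
Let $n\geq 3$, $D=n^2(n-1)/2$ and $0<r\leq 1/(20n)$. For infinitely many primes $p$, with $q=p^n$, there is an infinite tower of finite simplicial quotients of the building of $\PGL_n(\QQ_q)$, whose chambers carry $\FF_q$-linear Tanner codes $C_k$ ($k\geq 1$) as follows.

(1) Each local code of $C_k$ is an intersection of projective Reed-Solomon codes of length $q+1$ and degree less than $kq/(p-1)$.

(2) For $k=\lfloor r(p-1)\rfloor$, the rate of $C_k$ is at least $r^D/(3\cdot D!)$.

(3) For $k\leq (p-1)/(20n)$, the code $C_k$ has relative distance at least $1-2nk/(p-1)$. It is locally testable by reading the chambers around one vertex, with soundness depending only on $n$.

(4) The coordinatewise product satisfies $C_k\cdot C_{k'}\subset C_{k+k'}$.
\end{theo}

In particular, the larger code with a single Reed-Solomon condition at each face has constant rate and distance, however small the local rate. The proof of (3) also shows that Reed-Solomon Tanner codes of small local rate on the spherical buildings of $\GL_n(\FF_q)$ are locally testable (Corollary \ref{spherical}). This was asked in \cite{DELLM} as well.

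Good multiplicative locally testable codes have very recently been constructed in \cite{Cos}, on coset complexes over matrix algebras. The new content of Theorem \ref{1} is that it works on quotients of buildings, in every dimension, with Reed-Solomon conditions below the counting threshold. Its limitations are listed in Remark \ref{limits}.

In Section 2 we introduce the moduli spaces and their Hasse invariants. In Section 3 we define the codes and bound their rate. In the last section we prove distance and local testability, and deduce Theorem \ref{1}.

\section*{Notation}

\begin{itemize}
\item $n\geq 3$ is fixed, and $D=n^2(n-1)/2$.

\item $\FF=\FF_q$ has characteristic $p$ and algebraic closure $\Fb$, and $W=W(\Fb)$ is the ring of Witt vectors. $\QQ_q\subset W[1/p]$ is the unramified extension of $\QQ_p$ with residue field $\FF$. For $i\in\ZZ$, $x\mapsto x^{p^i}$ denotes a power of the Frobenius automorphism.

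\item For a finite set $X$, a \emph{word} is an element of $\FF^X$ and a \emph{code} is a subspace $C\subset\FF^X$. Its \emph{rate} is $\dim C/|X|$. We write $\dist$ for the Hamming distance divided by $|X|$. The \emph{relative distance} of $C$ is the least value of $\dist(f,0)$ for $0\neq f\in C$.

\item A \emph{projective Reed-Solomon code} of degree $d$ consists of the values of binary forms of degree $d$ on a set of representatives of $\PP^1(\FF)$, taken in any order. A nonzero codeword has at most $d$ zeros.
\end{itemize}

\section{Unitary moduli spaces}

\subsection{PEL datum}

Let $F$ be a totally real cyclic extension of $\QQ$ of degree $n$, let $E_0\subset \CC$ be an imaginary quadratic field, and put $E=FE_0$. Let $\Phi$ be the set of the $n$ embeddings of $E$ in $\CC$ over $E_0$.

Choose a central division algebra $B$ of dimension $n^2$ over $E$, with a positive involution $*$ of the second kind. An element $\beta\in B^\times$ with $\beta^*=-\beta$ defines an alternating form $\mathrm{Tr}_{B/\QQ}(x\beta y^*)$ on $B$. By approximation at the real places, we can choose $\beta$ so that the signature is $(1,n-1)$ at every $\tau\in\Phi$. We normalize this so that the bundles $\omega_\tau$ below have rank one. We also fix a $*$-stable order $\cO_B$ and an $\cO_B$-lattice on which the form is integral. This is a datum of the kind used in Section 2 of \cite{HTX}.

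Let $L\subset\CC$ be a number field which contains $E$ and splits $B$ along every $\tau$. Let $R$ be its ring of integers, with a sufficiently divisible multiple of $3$ inverted. For $N=3,9,27,\dots$, let $S_N$ be the moduli space over $R$ of polarized abelian schemes $A$ with $\cO_B$-action and principal level $N$ structure attached to this datum. By Section 5 of \cite{Ko} (see also 1.4.1 of \cite{La}), $S_N$ is a smooth projective $R$-scheme of relative dimension $n(n-1)$, and $S_N\ra S_3$ is a finite \'etale Galois cover.

For $\tau\in\Phi$, a primitive idempotent of $\cO_B\otimes R$ belonging to $\tau$ cuts out a summand $H_\tau\subset H^1_{\rm dR}(A)$ of rank $n$. Its Hodge filtration is a line subbundle $\omega_\tau$. The polarization identifies the Hodge bundle of $A$ with
\begin{equation}\label{hodge}
\bigoplus_{\tau\in\Phi}\big(\omega_\tau\oplus(H_\tau/\omega_\tau)^\vee\big)^{\oplus n}.
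\end{equation}

\subsection{The flag space and its line bundles}

Let $\mathcal{Y}_N\ra S_N$ be the space of complete flags
\[0=\cF^0_\tau\subset\cF_\tau^1=\omega_\tau\subset\cF_\tau^2\subset\cdots\subset\cF_\tau^n=H_\tau,\qquad\tau\in\Phi.\]
It is smooth and projective over $R$, of relative dimension $D$. Put $L_{\tau,j}=\cF_\tau^j/\cF_\tau^{j-1}$ for $1\leq j\leq n$, and read the index $j$ of $L_{\tau,j}$ modulo $n$. Define
\[\cN_j=\bigotimes_\tau\det(\cF_\tau^j/\omega_\tau)^{-1},\qquad \cA=\bigotimes_{j=2}^n\cN_j=\bigotimes_{\tau,j}L_{\tau,j}^{a_j},\]
where $a_1=0$ and $a_j=j-1-n$ for $2\leq j\leq n$. We extend $a_j$ periodically to $j\in\ZZ$.

\begin{lemma}\label{ample}
The line bundle $\cA$ is ample on $\mathcal{Y}_{N,\CC}$.
\end{lemma}

\begin{proof}
Over $\CC$ the Hodge bundle is nef \cite{Gr} and its determinant is ample (Chapter V of \cite{FC}). By (\ref{hodge}) each $(H_\tau/\omega_\tau)^\vee$ is nef. Hence so are its quotients $(\cF_\tau^j/\omega_\tau)^\vee$ on the flag space. Thus $\cN=\cN_2\otimes\cdots\otimes\cN_{n-1}$ is nef, and it is relatively ample over $S_N$.

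The bundle $\det H_\tau$ has a connection, so it is numerically trivial. By (\ref{hodge}) again, $\cN_n^{2n}$ is numerically the determinant of the Hodge bundle. So $\cN_n$ is pulled back from an ample bundle on $S_N$, and $\cN\otimes\cN_n^t$ is ample for large $t$. Then $\cA^t=\cN^{t-1}\otimes(\cN\otimes\cN_n^t)$ is ample.
\end{proof}

All degrees of subvarieties of the flag space will be taken with respect to $\cA$.

\begin{prop}\label{many}
After inverting finitely many more primes in $R$, there is an integer $c\geq 1$ such that the following holds on every geometric fibre $Y$ of every $\mathcal{Y}_N$.

(1) $\cA^c\otimes\cM$ is ample for each $\cM=\bigotimes L_{\tau,j}^{m_{\tau,j}}$ with all $|m_{\tau,j}|\leq n$.

(2) For $k\geq c$ one has $\dim H^0(Y,\cA^k)\geq k^D\deg Y/(2\cdot D!)$.
\end{prop}

\begin{proof}
By Lemma \ref{ample}, (1) holds on $\mathcal{Y}_{3,\CC}$ for large $c$. Enlarging $c$, we may assume that $\cA^c$ tensored with the anticanonical bundle is ample there, and that $\chi(\cA^k)\geq k^D\deg\mathcal{Y}_{3,\CC}/(2\cdot D!)$ for $k\geq c$. Ampleness is open on the base and is preserved by finite pull-back, which gives (1).

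In an \'etale cover, the Euler characteristic and the degree are both multiplied by the number of sheets. So Kodaira vanishing gives (2) in characteristic zero for all $N$. On the other fibres the degree is the same, and $\dim H^0$ is at least as large by semicontinuity.
\end{proof}

\subsection{Hasse invariants}

Until the end of Section 3, $p>n$ is a prime which is not invertible in $R$, is inert in $F$ and splits in $E_0$. There are infinitely many of these by the Chebotarev theorem. Put $q=p^n$, fix a map $R\ra\Fb$, and let $Y$ be the corresponding fibre of $\mathcal{Y}_N$.

The elements of $\Phi$ all induce the same prime $\fp$ of $E$, and Frobenius permutes them cyclically. We number them by $i\in\ZZ/n\ZZ$, so that Frobenius takes $i$ to $i+1$.

\subsubsection{The conjugate flags}

We have the Frobenius and Verschiebung maps
\[\sF:H_{i-1}^{(p)}\ra H_i,\qquad\sV:H_i\ra H_{i-1}^{(p)},\]
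with $\ker\sF=\mathrm{im}\,\sV=\omega_{i-1}^{(p)}$ and $\ker\sV=\mathrm{im}\,\sF$. Define a second complete flag in $H_i$ by
\[\cG_i^j=\sF\big((\cF_{i-1}^{j+1})^{(p)}\big)\quad(0\leq j<n),\qquad\cG_i^n=H_i.\]
Using $\sF$ for $j<n$ and $\sV$ for $j=n$, we get isomorphisms
\begin{equation}\label{graded}
\cG_i^j/\cG_i^{j-1}\simeq L_{i-1,j+1}^p,\qquad 1\leq j\leq n.
\end{equation}

Let $\mathrm{Fl}$ be the flag variety of $\Fb^n$, and let $\tilde Y\ra Y$ be the torsor of trivializations of all the $H_i$. The next lemma is a case of the smoothness results of \cite{Zh} and \cite{GK}. We include the short proof.

\begin{lemma}\label{smooth}
The map $\tilde Y\ra(\mathrm{Fl}\times\mathrm{Fl})^n$ given by the pairs $(\cF_i,\cG_i)$ is smooth.
\end{lemma}

\begin{proof}
Both varieties are smooth, so we check surjectivity on tangent spaces. For a deformation of a point over $\Fb[\epsilon]$, the crystalline structure identifies $H_i$ with the constant deformation of its fibre. Under this identification $\cG_i$ is constant, because $\sF$ is a map of crystals and the Frobenius of $\Fb[\epsilon]$ factors through $\Fb$.

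By Serre-Tate and Grothendieck-Messing theory, the lines $\omega_i$ can be deformed arbitrarily and independently. The same is then true of the flags $\cF_i$. Finally, changing the trivializations moves the $\cG_i$ in any prescribed direction.
\end{proof}

\subsubsection{The strata}

Let $w$ be a permutation of $\{1,\dots,n\}$. Consider the pairs of flags $(\cF,\cG)$ for which there is a basis with $\cF^j=\langle e_1,\dots,e_j\rangle$ and $\cG^j=\langle e_{w(1)},\dots,e_{w(j)}\rangle$ for all $j$. The closure $\Sigma_w\subset\mathrm{Fl}\times\mathrm{Fl}$ of this locus is a bundle of Schubert varieties, and is therefore normal (Theorem 3.2.2 of \cite{BK}).

On $\Sigma_w$, the extremal Pl\"ucker coordinate is a $\GL_n$-equivariant map
\begin{equation}\label{plucker}
\det\cG^j\ra\bigotimes_{l\leq j}\cF^{w(l)}/\cF^{w(l)-1},\qquad 1\leq j<n.
\end{equation}
By Chevalley's formula \cite{Ch}, its divisor is the sum, with multiplicity one, of the $\Sigma_{w\cdot(a\,b)}$ with $a\leq j<b$ and $\ell(w\cdot(a\,b))=\ell(w)-1$. Hence the product of the maps (\ref{plucker}) vanishes along every boundary divisor of $\Sigma_w$, to an order between $1$ and $n-1$, and nowhere else.

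Now let $w=(w_i)$ be an $n$-tuple of permutations, of length $\ell(w)=\sum\ell(w_i)$. Let $Y_w\subset Y$ be the closed subscheme where $(\cF_i,\cG_i)\in\Sigma_{w_i}$ for all $i$. By Lemma \ref{smooth}, $Y_w$ is normal and all its components have dimension $\ell(w)$. The longest $w$ gives $Y$. The identity gives a finite reduced scheme $Y_1$, defined by $\cF_i=\cG_i$ for all $i$.

By (\ref{graded}) we have $\bigotimes_i\bigotimes_{j<n}(\det\cG_i^j)^{-1}\simeq\cA^p$. So the product of the maps (\ref{plucker}) over all $i$ and $j$ is a section
\[\Ha_w\in H^0(Y_w,\cA^p\otimes\cM_w),\qquad\cM_w=\bigotimes_{i,l}L_{i,w_i(l)}^{n-l}.\]
This is a Hasse invariant of the stratum in the sense of \cite{EvdG} and \cite{GK}. Lemma \ref{smooth} gives
\begin{equation}\label{divisor}
\mathrm{div}(\Ha_w)=\sum_{w'}m_{w'}Y_{w'},\qquad 1\leq m_{w'}\leq n-1.
\end{equation}
Here $w'$ runs over the elements of length $\ell(w)-1$ below $w$. The divisors $Y_{w'}$ are reduced and have no common components.

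\subsubsection{Restriction to the smallest stratum}

\begin{prop}\label{restrict}
(1) $|Y_1|\leq(p+c)^D\deg Y$.

(2) If $(n-1)k\leq p-c$, then $H^0(Y,\cA^k)\ra H^0(Y_1,\cA^k)$ is injective.
\end{prop}

\begin{proof}
(1) Since $\cA^c\otimes\cM_w^{-1}$ is ample, (\ref{divisor}) gives $\deg Y_{w'}\leq(p+c)\deg Y_w$. Apply this along a maximal chain in the Bruhat order, which has $D$ steps.

(2) Suppose that $\xi\neq 0$ vanishes on $Y_1$. Choose $w$ of least length with $\xi|_{Y_w}\neq 0$. Then $\ell(w)>0$, and $\xi$ vanishes on every $Y_{w'}$ in (\ref{divisor}). As $Y_w$ is normal, $\xi^{n-1}/\Ha_w$ is a nonzero regular section of the inverse of $\cA^{p-(n-1)k}\otimes\cM_w$. The latter bundle is ample, and each component of $Y_w$ is projective of positive dimension. This is a contradiction.
\end{proof}

\section{Codes on quotients of the building}

\subsection{Definition of the codes}\label{codes}

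Let $V$ be a $\QQ_q$-vector space of dimension $n$ with a reference lattice. A \emph{chamber} is a chain of lattices $\Lambda=(\Lambda^j)_{j\in\ZZ}$ such that $\Lambda^{j-1}\subset\Lambda^j$ has index $q$, $\Lambda^{j-n}=p\Lambda^j$, and $\Lambda^0$ has the volume of the reference lattice. These are the chambers of the building of $\PGL(V)$. The class of $\Lambda^i$ is the vertex of type $i\in\ZZ/n\ZZ$ of $\Lambda$.

A \emph{panel} of type $j$ is the set of chambers with given $\Lambda^l$ for all $l\not\equiv j\bmod n$. Thus it consists of the $q+1$ chambers around a face of codimension one. A \emph{frame} of $\Lambda$ is a family of nonzero vectors $e_j\in\Lambda^j/\Lambda^{j-1}$ with $e_{j-n}=pe_j$.

Put $\lambda_j=\sum_{t=0}^{n-1}p^ta_{j-t}$. Then
\begin{equation}\label{rotate}
\lambda_{j+1}\equiv p\lambda_j\pmod{q-1}.
\end{equation}
The difference $a_{j+1}-a_j$ is $1-n$ for $j\equiv 1$ and is $1$ otherwise. Hence for $1\leq s\leq n-1$,
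\begin{equation}\label{ds}
d_s:=\lambda_{s+1}-\lambda_s=\frac{q-1}{p-1}-np^{s-1},\qquad 0<d_s<\frac{q}{p-1}.
\end{equation}

Let $\Gamma\subset\GL(V)$ be a discrete torsion-free group whose elements have unit determinant, with finitely many orbits on chambers. Its vertex stabilizers are finite, hence trivial. Let $X_\Gamma$ be the set of orbits of chambers. A \emph{word of weight $k$} is a $\Gamma$-invariant $\FF$-valued function on framed chambers such that
\[f(\Lambda,(t_je_j))=\prod_{j=1}^nt_j^{-k\lambda_j}\,f(\Lambda,(e_j)),\qquad t_j=t_{j+n}\in\FF^\times.\]
We choose one framed chamber over each element of $X_\Gamma$. This identifies the words of any weight with $\FF^{X_\Gamma}$, compatibly with products.

Let $\pi$ be a panel of type $j$. Fix the vectors $e_l$ for $l\not\equiv j,j+1$, and fix coordinates on the plane $\Lambda^{j+1}/\Lambda^{j-1}$. A nonzero vector $x=(x_1,x_2)$ of this plane determines a framed chamber in $\pi$, by $e_j=x$ and $\det(e_j,e_{j+1})=1$. We write $f_\pi(x)$ for the value of $f$ there. By (\ref{rotate}), $f_\pi$ is homogeneous of degree $kp^{j-s}d_s$ modulo $q-1$, for each $s$.

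\begin{defn}\label{defcode}
For $1\leq s\leq n-1$, the local code $RS_{\pi,s}$ consists of the functions
\[x\mapsto g\big(x_1^{p^{j-s}},x_2^{p^{j-s}}\big),\qquad g\text{ a binary form over $\FF$ of degree }kd_s.\]
Put $C_\pi=\bigcap_sRS_{\pi,s}$. The code $C_k(\Gamma)$ is the space of words $f$ of weight $k$ with $f_\pi\in C_\pi$ for every panel $\pi$.
\end{defn}

These conditions do not depend on the choices made in defining $f_\pi$. Each $RS_{\pi,s}$ is a projective Reed-Solomon code of degree $kd_s$, since Frobenius permutes $\PP^1(\FF)$. It is clear that
\begin{equation}\label{mult}
C_k(\Gamma)\cdot C_{k'}(\Gamma)\subset C_{k+k'}(\Gamma).
\end{equation}

\subsection{Uniformization of the smallest stratum}\label{unif}

\subsubsection{Systems of lattices}

Let $y\in Y(\Fb)$, with abelian variety $A$. Since $p$ splits in $E_0$, the $p$-divisible group of $A$ with its additional structures is determined by the summand of $A[\fp^\infty]$ cut out by a primitive idempotent of $\cO_{B,\fp}$. Let $M=\bigoplus_iM_i$ be the contravariant Dieudonn\'e module of this summand. Then $M_i/pM_i$ is the fibre of $H_i$, with Hodge line $\sV M_{i+1}/pM_i$.

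For $0\leq j\leq n$ let $M_i^j\subset M_i$ be the inverse image of $\cF_i^j$. Extend this to all $j\in\ZZ$ by $M_i^{j-n}=pM_i^j$. The condition $\cF_{i-1}^1=\omega_{i-1}$ reads
\begin{equation}\label{system}
\sF M_{i-1}^1=M_i^0.
\end{equation}
The condition $\cF_i=\cG_i$ says that $\sF M_{i-1}^{j+1}=M_i^j$ for all $j$.

Conversely, take any complete periodic chains of $W$-lattices $M_i^\bullet$ in the spaces $M_i[1/p]$ which satisfy (\ref{system}). Then $\bigoplus M_i^n$ is stable under $\sF$ and $\sV$, and has Hodge lines $M_i^1/M_i^0$. At $\bar\fp$ we take the dual lattice. By Dieudonn\'e theory we get an abelian variety with a $p$-power quasi-isogeny to $A$. It inherits the $\cO_B$-action, a prime-to-$p$ polarization and the level structure. Together with the flags $M_i^j/M_i^0$, it defines a point of $Y$.

\subsubsection{The arithmetic groups}

Now let $y\in Y_1$. The semilinear operator $p^{-1}\sF^n$ maps each $M_0^j$ onto itself. So its fixed vectors in $M_0[1/p]$ form a $\QQ_q$-space $V$ of dimension $n$, and the $M_0^j$ come from a chain of lattices in $V$. We take $M_0^0\cap V$ as reference lattice. For a chamber $\Lambda$ in $V$, put $\Lambda_W^j=W\Lambda^j$ and
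\[M_i^j(\Lambda)=\sF^i\Lambda_W^{i+j}.\]
This depends only on $i$ modulo $n$, and it defines a point $y(\Lambda)\in Y_1$.

Let $\Gamma_y(N)$ be the group of units of $\End_{\cO_B}(A)[1/p]$ which preserve the polarization, act trivially on $A[N]$, and have unit determinant on $V$. It acts faithfully on $V$, because the action on $V$ determines the action on the whole isocrystal of $A$.

\begin{lemma}\label{orbits}
The group $\Gamma_y(N)$ satisfies the hypotheses of Section \ref{codes}. The map $\Lambda\mapsto y(\Lambda)$ identifies $X_{\Gamma_y(N)}$ with a subset of $Y_1$, and these subsets form a partition of $Y_1$.
\end{lemma}

\begin{proof}
Composing with the quasi-isogenies to $A$, an isomorphism between the objects $y(\Lambda)$ and $y(\Lambda')$ is the same as an element of $\Gamma_y(N)$ carrying one chain to the other. The determinant condition holds because the two chains have the same volume. This gives the identification, and the number of orbits is finite since $Y_1$ is finite.

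Objects of $S_N$ have no automorphisms, so chamber stabilizers are trivial and the group is discrete. It is torsion-free because it acts faithfully on the $3$-adic Tate module, and trivially modulo $3$. Finally, starting from $y(\Lambda)$ instead of $y$ gives the same space $V$ and the same set of chambers.
\end{proof}

\subsection{Automorphic forms as codewords}

A frame $e$ of $\Lambda$ gives the basis $\sF^ie_{i+j}$ of the fibre of $L_{i,j}$ at $y(\Lambda)$, for $1\leq j\leq n$. These bases correspond to each other under (\ref{graded}). For $j<n$ this is clear, and for $j=n$ it follows from $\sV\sF^ie_{i+n}=\sF^{i-1}e_i$.

We thus get a basis of the fibre of $\cA$. Replacing each $e_j$ by $t_je_j$ multiplies it by $\prod t_j^{\lambda_j}$. So the values of a section $\xi\in H^0(Y,\cA^k)$ in these bases form a word $f_\xi$ of weight $k$ for $\Gamma_y(N)$, with values in $\Fb$.

\begin{prop}\label{codeword}
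The word $f_\xi$ belongs to $C_k(\Gamma_y(N))\otimes_\FF\Fb$.
\end{prop}

\begin{proof}
Fix a panel $\pi$ of type $j$, a chamber $\Lambda\in\pi$, and $1\leq s\leq n-1$. Put $i=j-s$. Let $\PP$ be the projective line of lines in $\sF^i\Lambda_W^{j+1}/\sF^i\Lambda_W^{j-1}$. A point $u\in\PP(\Fb)$ determines a periodic chain of $W$-lattices $\Lambda_u$: we take $\Lambda_u^l=\Lambda_W^l$ for $l\not\equiv j$, and we let $\sF^i\Lambda_u^j$ be the inverse image of $u$. Put
\[M_t^l(u)=\sF^t\Lambda_u^{t+l},\qquad i\leq t<i+n.\]
These lattices satisfy (\ref{system}). At the step from $i+n-1$ to $i$, this uses that $\Lambda_u^i=\Lambda_W^i$ is stable under $p^{-1}\sF^n$. So they define a point $\phi(u)\in Y$, at which $\cF_t=\cG_t$ for all $t\not\equiv i$. The points of $\PP$ which come from lines in $\Lambda^{j+1}/\Lambda^{j-1}$ are sent to the points $y(\Lambda')$ with $\Lambda'\in\pi$.

We show that $\phi$ is a morphism, by the construction of Moret-Bailly \cite{MB}. In the Dieudonn\'e module $\bigoplus_tM_t^n(u)$, only the summand $t=j$ depends on $u$. Replacing it by $\sF^j\Lambda_W^{j+n\pm1}$ gives two Dieudonn\'e modules $M^-\subset M^+$. Their quotient has length two and is killed by $\sF$ and $\sV$. Hence the $p$-divisible group of $M^+$ contains a subgroup $\alpha_p^2$, with cotangent space
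\[\sV M^+/\sV M^-=\sF^{j-1}\Lambda_W^{j+1}/\sF^{j-1}\Lambda_W^{j-1}.\]
The ring $\cO_{E,\fp}$ acts on this space by scalars. The projective line of this space carries a tautological subgroup of order $p$ of $\alpha_p^2$. Divide by it, and pull back along the morphism $u\mapsto\sF^{s-1}u$, which is an iterated relative Frobenius.

We obtain a $p$-divisible group over $\PP$ whose Dieudonn\'e module at $u$ is $\bigoplus_tM_t^n(u)$. It is quasi-isogenous to the constant group of $y$, so it comes from a morphism $\PP\ra S_N$ (Chapter 6 of \cite{RZ}). Since $i\not\equiv j$, the isogeny identifies $H_i$ with the constant bundle $\sF^i\Lambda_W^{i+n}/\sF^i\Lambda_W^i$. We put on it the flag given by $M_i^\bullet(u)$, and then define $\cF_t=\cG_t$ successively for $i<t<i+n$. The equalities $\cF_t^1=\omega_t$ hold at all points, hence on $\PP$. This gives the morphism $\phi$.

On $\PP$, (\ref{graded}) gives $L_{i+t,l}\simeq L_{i,l+t}^{p^t}$ for $0\leq t<n$. Therefore
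\[\phi^*\cA\simeq\bigotimes_{l=1}^nL_{i,l}^{\lambda_l},\]
compatibly with the bases attached to frames. Here $L_{i,s}$ is the tautological subbundle, $L_{i,s+1}$ is the tautological quotient, and the other factors are constant. So $\phi^*\xi$ is a binary form of degree $k(\lambda_{s+1}-\lambda_s)=kd_s$. The value $(f_\xi)_\pi(x)$ is the value of this form at $\sF^ix$, whose coordinates are $x_1^{p^i},x_2^{p^i}$. Thus $(f_\xi)_\pi\in RS_{\pi,s}\otimes\Fb$.
\end{proof}

\begin{coro}\label{rate}
Let $c\leq k\leq(p-c)/(n-1)$. There is a group $\Gamma$ as in Section \ref{codes}, with a decreasing sequence of normal subgroups $\Gamma'$ of finite index and trivial intersection, such that every $C_k(\Gamma')$ has rate at least
\[\frac{1}{2\cdot D!}\Big(\frac{k}{p+c}\Big)^D.\]
\end{coro}

\begin{proof}
By Propositions \ref{restrict}(2) and \ref{codeword}, $H^0(Y,\cA^k)$ embeds in the direct sum of the spaces $C_k(\Gamma_y(N))\otimes\Fb$ over the parts of the partition in Lemma \ref{orbits}. The lengths of these codes add up to $|Y_1|$. By Propositions \ref{many}(2) and \ref{restrict}(1), one of them has at least the stated rate.

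Choose a base point in each part at level $3$. A part at level $N$ maps onto a part at level $3$, so it contains a point $y$ above a base point $y_0$. Then $\Gamma_y(N)$ is the kernel of the action of $\Gamma_{y_0}(3)$ on $A[N]$. There are finitely many base points, so the same $y_0$ occurs for infinitely many $N$. We take $\Gamma=\Gamma_{y_0}(3)$ and the corresponding kernels.
\end{proof}

\section{Local testability of the codes}

\subsection{Preliminary}

In Sections 4.1 to 4.3, $q$ is any prime power which is large in terms of $n$.

\subsubsection{Chamber systems}

A \emph{chamber system} of rank $m\leq n$ is a finite set $X$ with $m$ partitions into \emph{panels} of size $q+1$, indexed by a set $I$ of types. For $J\subset I$, a \emph{residue} of type $J$ is a class of the equivalence relation generated by the panels with type in $J$. We assume that $X$ is a single residue of type $I$. We also assume that each residue of rank two is the set of $\FF$-points of
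\[Z=\PP^1\times\PP^1\qquad\text{or}\qquad Z=\{(x,y)\in\PP^2\times\PP^2:\ x\cdot y=0\},\]
with the fibres of the two projections as panels. We call these fibres \emph{lines}. An \emph{$i$-vertex} is a residue of type $I\setminus\{i\}$.

We give $X$ the uniform probability measure, with expectation $\EE$. On real functions on $X$, let $\Pi_J$ be the operator of averaging over residues of type $J$. Put $\nabla_j=1-\Pi_{\{j\}}$. The following is a form of Garland's method, cf. \cite{DJ} and \cite{Op}.

\begin{lemma}\label{garland}
For $J,J'\subset I$ and any real function $\psi$, we have
\[\|\psi-\Pi_J\psi\|^2\leq2\sum_{j\in J}\|\nabla_j\psi\|^2,\qquad\|\Pi_J\Pi_{J'}-\Pi_{J\cup J'}\|\leq\vartheta,\]
where $\vartheta=O_n(q^{-1/2})$.
\end{lemma}

\begin{proof}
Put $\theta=q^{-1/2}$. The normalized incidence matrix of a projective plane has second singular value $\sqrt q/(q+1)$. Hence $\|\Pi_{\{i\}}\Pi_{\{j\}}-\Pi_{\{i,j\}}\|\leq\theta$, and the nonzero eigenvalues of $\nabla_i+\nabla_j$ are at least $1-\theta$. This gives $\nabla_i\nabla_j+\nabla_j\nabla_i\geq-\theta(\nabla_i+\nabla_j)$. Summing over pairs, the operator $\Delta=\sum_{j\in J}\nabla_j$ satisfies $\Delta^2\geq(1-n\theta)\Delta\geq\Delta/2$. Its kernel is the image of $\Pi_J$, and the first inequality follows.

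Let $T$ be a product of at most $2n$ operators $\Pi_{\{j\}}$, in which the set of indices is exactly $J$. The commutators of the factors have norm at most $2\theta$, so $\|\nabla_jT\|\leq4n\theta$ for $j\in J$. As $\Pi_JT=\Pi_J$, the first inequality gives $\|T-\Pi_J\|=O_n(\theta)$. Apply this to such products $T$ and $T'$ for $J$ and $J'$, and to $TT'$.
\end{proof}

\subsubsection{Tanner codes}

Suppose given a code $C_\pi\subset\FF^\pi$ for each panel. The \emph{Tanner code} $C(X)$ consists of the words whose restriction to each panel $\pi$ lies in $C_\pi$. Each residue $v$ has its own Tanner code $C(v)$.

\begin{lemma}\label{distance}
If every $C_\pi$ has relative distance at least $1-r$, then $C(X)$ has relative distance at least $1-2mr$.
\end{lemma}

\begin{proof}
Let $\psi$ be the indicator function of the support of a nonzero codeword, and let $\mu=\EE\psi$. Then $\|\nabla_j\psi\|^2=\EE[\psi\cdot(1-\Pi_{\{j\}}\psi)]\leq r\mu$. Lemma \ref{garland} gives $\mu(1-\mu)\leq2mr\mu$.
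\end{proof}

The group $G=\SL_2\times\SL_2$, respectively $\SL_3$, acts on $Z$ and on its line bundles $\cO(a,b)$. A word of bidegree $(a,b)$ is a choice of a vector in the fibre of $\cO(a,b)$ at each point of $Z(\FF)$.

\begin{defn}
The local codes on $X$ are \emph{admissible} if each residue of rank two has the following form, after rescaling the coordinates and applying an automorphism of $\FF$ to all symbols. Its words are the words of some bidegree $(a,b)$ with $0\leq a,b\leq q/(20n)$. Its local codes form a $G(\FF)$-stable family of subspaces $C_\ell\subset H^0(\ell,\cO(a,b))$, indexed by the rational lines.
\end{defn}

By Lemma \ref{distance}, for admissible local codes the Tanner code of every residue has relative distance at least $1/2$.

For a word $f$ and a type $j$, consider the distance from $f$ to the set of words which satisfy all the conditions of type $j$. Let $\rho(f)$ be the maximum of these distances over $j\in I$. We shall prove the following statement by induction on $m$, for $2\leq m\leq n$.

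\medskip
\noindent$(\mathrm{R}_m)$ \emph{For each $\eta>0$ there are $\epsilon>0$ and $q_0$, depending only on $\eta$ and $n$, with this property. For $q\geq q_0$ and admissible local codes in rank $m$, the inequality $\rho(f)\leq\epsilon$ implies $\dist(f,C(X))\leq\eta$.}

\subsection{Residues of rank two}

We use the method of Polishchuk-Spielman \cite{PS}. It was adapted in \cite{DLZ} to an affine version of the flag variety over a prime field. The next lemma holds over all large finite fields.

\begin{lemma}\label{exact}
Let $0\leq a,b\leq q/8$. Let $f$ be a word of bidegree $(a,b)$ whose restriction to each rational line $\ell$ comes from $H^0(\ell,\cO(a,b))$. Then $f$ comes from $H^0(Z,\cO(a,b))$.
\end{lemma}

\begin{proof}
For $\PP^1\times\PP^1$ this is the usual description of a tensor product of codes. In the other case, view $f$ as a bihomogeneous function of nonzero vectors $x,y\in\FF^3$ with $x\cdot y=0$. The group $(\FF^\times)^3$ acts by $(x,y)\mapsto(tx,t^{-1}y)$, and its action on words is diagonalizable. So we may assume that $f\neq 0$ and $f(tx,t^{-1}y)=t^\nu f(x,y)$, where $\nu\in\ZZ^3$ is defined modulo $q-1$.

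Taking $t$ scalar shows that $\sum\nu_i\equiv a-b$. Choose the representative with $\sum\nu_i=a-b$ for which $\sum\nu_i^2$ is least. Its entries differ by at most $q-1$. Write $\nu=\nu^+-\nu^-$ for its positive and negative parts. If three real numbers have sum zero and differ by at most $q-1$, their positive parts have sum at most $2(q-1)/3$. Applying this to the $\nu_i-(a-b)/3$, we get
\[b+\sum_i\nu_i^+\leq\tfrac23(q-1)+\max(a,b)<q-2.\]

On the plane $u_1+u_2+u_3=0$, the functions $g_1(u)=f(u,(1,1,1))$ and $g_2(u)=f((1,1,1),u)$ are forms of degrees $a$ and $b$. Let $\Omega$ be the set where all $x_i$ and $y_i$ are nonzero. On $\Omega$ we have $f(x,y)=x^\nu g_2(u)$, with $u_i=x_iy_i$. In particular
\[u^{\nu^-}g_1(u)=u^{\nu^+}g_2(u)\]
at the $q-2$ rational points of the projective line where $u_1u_2u_3\neq0$. By the degree bound this is an identity of forms.

The $u_i$ are pairwise coprime linear forms, so $g_2=u^{\nu^-}g_3$ for some form $g_3$. Hence $f$ agrees on $\Omega$ with $x^{\nu^+}y^{\nu^-}g_3(u)$, which is a polynomial of bidegree $(a,b)$. The complement of $\Omega$ has measure $O(1/q)$, so the two agree everywhere by Lemma \ref{distance}.
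\end{proof}

\begin{prop}\label{ranktwo}
The statement $(\mathrm{R}_2)$ holds.
\end{prop}

\begin{proof}
We may assume $\eta\leq1/10$. Put $e=\lfloor\eta q/10\rfloor$, so that $a+e$ and $b+e$ are at most $q/8$. Let $f_1,f_2$ be words within distance $\epsilon$ of $f$ which satisfy the conditions on the first and the second family of lines.

The space $H^0(Z,\cO(e,e))$ has dimension $(e+1)^{\dim Z}$. So for $\epsilon$ small it contains a section $\xi\neq0$ which vanishes wherever $f_1\neq f_2$. By Lemma \ref{exact}, the word $\xi f_1=\xi f_2$ comes from a section $\zeta$ of $\cO(a+e,b+e)$.

On the open Bruhat cell, $\xi$ is a polynomial of degree at most $3e$. By the Schwartz-Zippel lemma it vanishes on a fraction at most $3(e+1)/q\leq\eta/2$ of $Z(\FF)$. Call a rational line \emph{good} if $\xi$ is not identically zero on it. Each family of lines is parametrized by $\PP^\delta$, where $\delta=\dim Z-1$. Every affine chart of $\PP^\delta$ contains at least $q^\delta/2$ good lines.

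We claim that $\xi$ divides $\zeta$. Suppose not. Remove the common components of their divisors, to get sections $\xi'$ and $\zeta'$ of bidegrees $(e_1,e_2)\neq(0,0)$ and $(a',b')$, with $a',b'\leq q/8$. By symmetry we may assume $e_2\geq e_1$. Take the resultant of $\xi'$ and $\zeta'$ along the fibres of the first projection, on which they have degrees $e_2$ and $b'$. It is a nonzero form on $\PP^\delta$, whose divisor is the push-forward of the intersection cycle of $\xi'$ and $\zeta'$. So its degree is $e_1b'+e_2a'$ for $\delta=1$, and $e_1b'+e_2a'+e_2b'$ for $\delta=2$. In both cases it is at most $3e_2q/8$.

On a good line, $\xi'$ divides $\zeta'$. The Sylvester matrix then has corank at least $e_2$, so the resultant vanishes there to order at least $e_2$. Now the orders of vanishing of a nonzero polynomial at the points of $\FF^\delta$ add up to at most $q^{\delta-1}$ times its degree \cite{DKSS}. We obtain $e_2q^\delta/2\leq3e_2q^\delta/8$, which is absurd.

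Thus $g=\zeta/\xi$ is a section of $\cO(a,b)$. It equals $f_1$ or $f_2$ on each good line, and $\dist(f,g)\leq\epsilon+\eta/2\leq\eta$.

It remains to show that $g|_\ell\in C_\ell$ for an arbitrary rational line $\ell$. Let $U\simeq\mathbf{A}^\delta$ be the unipotent radical of a parabolic subgroup opposite to the stabilizer of $\ell$. The lines $u\ell$ form an affine chart. Let $\alpha$ be a linear form on $H^0(\ell,\cO(a,b))$ which kills $C_\ell$. The entries of $u^{\pm1}$ are affine functions on $U$, so $u\mapsto\alpha((u^{-1}g)|_\ell)$ is a polynomial of degree at most $a+b<q/2$. By $G(\FF)$-stability it vanishes whenever $u\ell$ is good. Hence it is zero, and we evaluate it at $u=1$.
\end{proof}

\subsection{Residues of higher rank}

We use a local correction argument, as in \cite{KKL}, \cite{DELLM} and \cite{DLZ}. It is arranged so that the constants do not depend on $q$.

Let $m\geq3$, and let the local codes be admissible. Consider a family of words $(f_i)_{i\in I}$ such that $f_i|_v\in C(v)$ for every $i$-vertex $v$. For $i\neq j$, let $\chi_{ij}$ be the indicator function of the union of those residues of type $I\setminus\{i,j\}$ on which $f_i$ and $f_j$ are not identical. On such a residue both are codewords, so they differ on at least half of it. Put $\Theta=\sum\EE\chi_{ij}$, summed over unordered pairs.

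\begin{prop}\label{correct}
Assume $(\mathrm{R}_{m-1})$. There is $\Theta_0>0$, depending only on $n$, with the following property. If $\Theta\leq\Theta_0$, then some codeword of $C(X)$ is within distance $32\Theta$ of every $f_i$.
\end{prop}

\begin{proof}
Let $\eta_1=1/(128m)$, and let $\epsilon_1\leq\eta_1$ be given for it by $(\mathrm{R}_{m-1})$. Take $\Theta_0$ small and $q$ large, so that $\vartheta\leq1/8$ and $m^2(\Theta_0+4\vartheta)\leq\epsilon_1$.

Suppose $\Theta>0$, and let $\mu=\EE\chi_{ij}$ be its largest term. Choose a third type $k$. Wherever $f_i\neq f_j$, one of $\chi_{ik}$ and $\chi_{jk}$ equals $1$. Exchanging $i$ and $j$ if necessary, we get $\EE[\chi_{ij}\chi_{ik}]\geq\mu/4$. Write $\Pi=\Pi_{I\setminus\{i\}}$. Lemma \ref{garland}, applied to $I\setminus\{i,j\}$ and $I\setminus\{i,k\}$, gives
\begin{equation}\label{heavy}
\EE[(\Pi\chi_{ij})(\Pi\chi_{ik})]\geq\mu/4-\vartheta\mu\geq\mu/8.
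\end{equation}

Define two functions on the set of $i$-vertices:
\[h=\sum_{l\neq i}\Pi\chi_{il},\qquad h'=\sum_{\{l,l'\}\not\ni i}\Pi\chi_{ll'}.\]
Let $\psi$ be the indicator function of the set where $h\geq1/16$. The complement of this set contributes at most $\mu/16$ to (\ref{heavy}), so $\EE\psi\geq\mu/16$. Lemma \ref{garland}, applied to $I\setminus\{i\}$ and $I\setminus\{l,l'\}$, now gives
\[\EE[\psi h']\leq m^2\big(\mu\,\EE\psi+\vartheta\sqrt{\mu\,\EE\psi}\big)\leq m^2(\mu+4\vartheta)\,\EE\psi.\]
Hence there is an $i$-vertex $v$ with $h(v)\geq1/16$ and $h'(v)\leq\epsilon_1$.

On $v$, the words $f_l$ with $l\neq i$ are within distance $\epsilon_1$ of each other. For each type $l'\neq i$, one of them satisfies all conditions of type $l'$, namely any $f_l$ with $l\neq i,l'$. So $\rho(f_j|_v)\leq\epsilon_1$. By $(\mathrm{R}_{m-1})$ there is $g\in C(v)$ within distance $2\eta_1$ of every $f_l|_v$ with $l\neq i$.

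Replace $f_i$ by $g$ on $v$. The new value of $h(v)$ is at most $4m\eta_1=1/32$, so $\Theta$ drops by at least $|v|/(32|X|)$. Repeat this until $\Theta=0$. At that point all the words coincide and form a codeword. The modified vertices have total measure at most $32$ times the initial $\Theta$.
\end{proof}

The \emph{vertex test} chooses a type $i$ and a chamber uniformly at random. It reads $f$ on the $i$-vertex $v$ containing that chamber, and accepts if $f|_v\in C(v)$. Codewords are always accepted.

\begin{prop}\label{test}
The statement $(\mathrm{R}_m)$ holds for $2\leq m\leq n$. Moreover there is $\sigma_n>0$ such that, for $3\leq m\leq n$ and admissible local codes, the vertex test rejects any word $f$ with probability at least $\sigma_n\dist(f,C(X))$.
\end{prop}

\begin{proof}
By Proposition \ref{ranktwo} we may take $m\geq3$ and assume $(\mathrm{R}_{m-1})$. Let $\epsilon'$ correspond to $\eta'$ in that statement, and suppose $\rho(f)\leq\epsilon$. Define $f_i$ by taking a nearest codeword on each $i$-vertex. The average of $\rho(f|_v)$ over the $i$-vertices is at most $m\epsilon$. By Markov's inequality,
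\[\dist(f,f_i)\leq\eta'':=\eta'+m\epsilon/\epsilon'.\]
Hence $\EE\chi_{ij}\leq4\eta''$ and $\Theta\leq2m^2\eta''$. For small $\eta''$, Proposition \ref{correct} gives $\dist(f,C(X))\leq(1+64m^2)\eta''$. Choosing first $\eta'$ and then $\epsilon$ small proves $(\mathrm{R}_m)$.

Now let $f$ be rejected with probability $\varrho$. Let $f_i$ be $f$ on the accepted $i$-vertices and $0$ on the others. Then $\dist(f,f_i)\leq m\varrho$ and $\Theta\leq m^2\varrho$. If $m^2\varrho\leq\Theta_0$, Proposition \ref{correct} gives $\dist(f,C(X))\leq33m^2\varrho$. Otherwise $\varrho\geq\Theta_0/m^2$. The claim follows in both cases.
\end{proof}

\subsection{Constructing the family of codes}

We return to $q=p^n$ and the codes of Definition \ref{defcode}.

\begin{lemma}\label{admissible}
The set $X_\Gamma$ is a chamber system of rank $n$. For $k\leq(p-1)/(20n)$, the local codes of $C_k(\Gamma)$ are admissible.
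\end{lemma}

\begin{proof}
The building is connected by galleries. Since $\Gamma$ preserves types and has trivial vertex stabilizers, each proper residue of the building maps bijectively onto a residue of $X_\Gamma$.

Consider a residue of rank two. As $n\geq3$, there is a type $i$ which does not occur in it. Write its types as $j=i+s$ and $j'=i+s'$, with $1\leq s<s'\leq n-1$. If $s'=s+1$, the residue is the set of flags in $\Lambda^{j+2}/\Lambda^{j-1}$. Otherwise it is a product of two projective lines.

Apply $x\mapsto x^{p^{-i}}$ to all symbols. By (\ref{rotate}), the words of weight $k$ become the words of the line bundle which has degrees $kd_s$ and $kd_{s'}$ on the two families of lines. The codes $RS_{\pi,s}$ and $RS_{\pi',s'}$, for panels of types $j$ and $j'$, become its spaces of sections on these lines. They contain the local codes, which form a $G(\FF)$-stable family because Definition \ref{defcode} does not depend on coordinates. The bound on the degrees follows from (\ref{ds}).
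\end{proof}

\begin{theo}\label{main}
Let $0<r\leq1/(20n)$. Let $p$ be inert in $F$, split in $E_0$, and sufficiently large. There is a group $\Gamma\subset\GL_n(\QQ_q)$ as in Section \ref{codes}, with a decreasing sequence of normal subgroups $\Gamma'$ of finite index and trivial intersection, for which the following holds. The quotients of the building by the $\Gamma'$ are finite simplicial complexes of unbounded size, and the codes $C_k=C_k(\Gamma')$ satisfy (1) to (4) of Theorem \ref{1}.
\end{theo}

\begin{proof}
For large $p$, the integer $k=\lfloor r(p-1)\rfloor$ lies in the range of Corollary \ref{rate}, and $(k/(p+c))^D\geq2r^D/3$. That corollary provides the groups and proves (2). The sizes are unbounded because the building is infinite and the intersection is trivial.

Only finitely many conjugacy classes of $\Gamma$ move some vertex by a distance at most $2$. After discarding finitely many terms, no nontrivial element of any $\Gamma'$ does so, and the quotients are simplicial.

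Statement (1) follows from Definition \ref{defcode} and (\ref{ds}), and (4) is (\ref{mult}). Statement (3) follows from Lemmas \ref{admissible} and \ref{distance} and Proposition \ref{test}. The test reads one symbol for each complete flag in $\FF^n$, a number independent of $\Gamma'$.
\end{proof}

\subsection{Complement}

The results of Sections 4.1 to 4.3 apply directly to spherical buildings, over any large finite field.

\begin{coro}\label{spherical}
Let $X$ be the set of complete flags in $\FF_q^n$. Fix a line bundle on the flag variety whose degrees on the $n-1$ families of lines lie between $0$ and $q/(20n)$. Impose on each panel the Reed-Solomon code of its sections. Then the Tanner code $C(X)$ has the property $(\mathrm{R}_{n-1})$. For $n\geq4$ and $q$ large, the vertex test has soundness at least $\sigma_n$.
\end{coro}

\begin{proof}
These local codes are admissible, so Proposition \ref{test} applies.
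\end{proof}

\begin{rk}\label{limits}
Keeping only the condition $RS_{\pi,1}$ on each panel gives a Reed-Solomon Tanner code which contains $C_k(\Gamma')$. It satisfies the same bounds for rate and distance, and it is multiplicative. We prove local testability only for the subcode $C_k(\Gamma')$.

The rate bound uses the field $\QQ_{p^n}$ and the groups of Section \ref{unif}. We make no claim about buildings over $\QQ_p$ or about other lattices. We neither use nor prove the Ramanujan property for these quotients, and we do not consider the complexity of constructing them.
\end{rk}

\end{document}
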